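\documentclass{amsproc}

\usepackage{a4wide}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Real}{\mathbb{R}}

\begin{document}

\title{The Berger--Simons theorem for sub-Riemannian manifolds}
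\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The holonomy of sub-Riemannian manifolds of arbitrary corank and step is studied. For the Schouten connection there is no Berger list: every connected Lie subgroup of $\SO(m)$ occurs already in corank one. For the canonical connection, which depends only on the metric, the theorems of de~Rham and Berger--Simons hold with no new exceptions. If a non-Riemannian manifold is nowhere a product, then its holonomy is locally transitive on a dense open set of unit horizontal vectors. All holonomy invariant Lagrangians are found, which extends Szab\'o's classification of Berwald metrics to sub-Riemannian geometry.
\end{abstract}

\maketitle

\section{Introduction}

Consider a Riemannian manifold whose restricted holonomy group is not transitive on the unit sphere. If the group is reducible, then the manifold is locally a product \cite{dR}. If it is irreducible, then the manifold is locally symmetric of rank at least two \cite{Ber,Sim}. From these theorems Szab\'o \cite{Sz} obtained all Finsler metrics that have the same parametrized geodesics as a Riemannian metric.

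In sub-Riemannian geometry, holonomy was introduced in \cite{FGR} and developed further in \cite{CGJK}. Galaev \cite{Gal} classified the horizontal holonomy algebras of K-contact manifolds and observed that they need not obey the de~Rham theorem. Related results appear in \cite{GLL,Kok}. These classifications concern contact distributions, for which the Reeb field supplies a complement.

Here we ask what remains of the Riemannian theory for an arbitrary bracket-generating distribution $D$ with a metric $g$. Nothing is assumed about the corank, the step, the regularity of $D$, or symmetries.

In Section \ref{secHor}, we show that the holonomy of the Schouten connection is unrestricted once the complement to $D$ may be chosen freely. For this reason, in Section \ref{secCan} we pass to the canonical connection of Zelenko and Li \cite{ZL,BR}. It is determined by $(D,g)$ alone, and for $D=TM$ it is the Levi-Civita connection. It is non-linear in general, so we describe its holonomy through orbits and invariants, as in the formulation of Simons. Section \ref{secA} attaches a diagonalizable operator to each invariant.

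Section \ref{secCarnot} is the core of the paper. It excludes non-holonomic analogues of the symmetric spaces of higher rank. An invariant on a Carnot group yields a Lax equation for a pseudo-differential idempotent, and the finite dimension of the group forces the symbol of this idempotent to be rational along certain helices. In Section \ref{secDec}, we convert the resulting algebraic information into a product decomposition.

The main results are proved in Section \ref{secClassif}. If $D\neq TM$ and no open subset of $M$ is a product, then the holonomy is locally transitive on a dense open set of unit vectors of $D$ (Theorem \ref{thTrans}). A Lagrangian on $D$, homogeneous of degree two, is holonomy invariant exactly when all normal geodesics are its extremals. Every such Lagrangian comes from a local decomposition $M_0\times M_1\times\cdots\times M_r$ with a Riemannian factor $M_0$, and it depends on the components tangent to $M_1,\dots,M_r$ only through their lengths. For complete simply connected manifolds the decomposition is global (Theorem \ref{thClass}). Section \ref{secEx} contains applications and examples.

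Quadratic Lagrangians of this kind are the subject of the affine equivalence problem of Jean, Maslovskaya and Zelenko \cite{JMZ}; for distributions of step two see \cite{LZ,SZ}. The map $\Phi$ below, the linear system determining it, and the passage to the nilpotent approximation are modelled on \cite{JMZ}. The comparison of two invariant 2-forms is an idea of Topalov and Matveev \cite{TM}. For sprays, the variational description of holonomy invariants is known, see \cite{EM}. The formal operator calculus is that of soliton theory \cite{Dickey}, and the final matrix argument in Proposition \ref{propBlocks} is close to \cite{MT}.

\section{Horizontal holonomy}\label{secHor}

Throughout the paper, $(M,D,g)$ is a smooth connected sub-Riemannian manifold of dimension $n$, with $D$ bracket-generating of rank $m\geq2$. We call it {\it a product} if it is isometric to the direct product of two sub-Riemannian manifolds of positive dimension. The factors may be Riemannian or one-dimensional.

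A {\it rigging} is a complement $D'$ to $D$ in $TM$. Let $\pr:TM\to D$ be the projection along $D'$. The {\it Schouten connection} is the unique metric horizontal connection $\nabla$ on $D$ with
\begin{equation}\label{torsion}
\nabla_XY-\nabla_YX=\pr[X,Y],\quad X,Y\in\Gamma(D).
\end{equation}
Its parallel transports along horizontal loops form the {\it horizontal holonomy group}.

\begin{theorem}\label{thAll}
Every connected Lie subgroup $H\subset\SO(m)$ is the horizontal holonomy group of a rigged sub-Riemannian manifold of rank $m$ and dimension $m+1$.
\end{theorem}

{\bf Proof.} Let $M=\{(y,z)\in\Real^m\times\Real\,|\,|y|<1\}$, $\theta=dz+y_1dy_2$ and $D=\ker\theta$. Choose a basis $A_j$ of the Lie algebra of $H$. On the unit $(y_1,y_2)$-disc choose small non-closed 1-forms $\beta_j$ supported in pairwise disjoint closed discs that miss the origin. Put $\phi=\sum\beta_jA_j$. The connection $d+\phi$ over the disc has holonomy group $H$. Write its curvature as $R\,d\theta$ with a matrix function $R$, and define the $\Real^m$-valued form
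$$\vartheta=dy+\phi y-\theta\,Ry.$$
Then $d\vartheta+\phi\wedge\vartheta$ is a multiple of $\theta$, so it vanishes on $D\times D$. Since $\phi$ is small, $\vartheta|_D$ is an isomorphism. Set $g=|\vartheta|^2$ and $D'=\ker\vartheta$. The connection given by $\vartheta(\nabla_XY)=X\vartheta(Y)+\phi(X)\vartheta(Y)$ is metric and satisfies \eqref{torsion}, hence it is the Schouten connection.

Its holonomy group lies in $H$. Conversely, to any loop at the origin of the disc we may add loops in a neighbourhood of the origin, where $\phi=0$, so that $\int y_1dy_2$ becomes zero. The transport is unchanged, and the new loop lifts to a horizontal loop. \qed

\section{The canonical connection}\label{secCan}

Let $\pi:T^*M\to M$ be the projection and $\sigma=dp\wedge dq$. Hamiltonian fields are defined by $\iota_{\vec f}\,\sigma=-df$. For a covector $\lambda$, let $u(\lambda)\in D$ be the vector $g$-dual to $\lambda|_D$. The kernel of $u$ is the annihilator $D^\bot$ of $D$. Put $h=\frac12|u|^2$. The {\it normal geodesics} are the projections of the trajectories of $\vec h$ with $h\neq0$.

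A dot denotes the Lie derivative along $\vec h$. We identify the vertical space $V_\lambda=\ker\pi_*$ with the cotangent space of $M$. For a vertical field $v$ and any field $Z$,
\begin{equation}\label{vert}
\sigma(v,Z)=v(\pi_*Z),\qquad \pi_*\dot v=-u(v).
\end{equation}

A covector $\lambda\notin D^\bot$ is {\it ample} if the vertical fields and their iterated derivatives span $T_\lambda T^*M$. The ample covectors form an open set $\cA$ which is dense in every fibre, see \cite[Proposition 5.23]{ABR} and \cite[Section 2]{JMZ}. Let $\cA^0\subset\cA$ be the dense open set on which, for each $k$, the span of the derivatives of order at most $k$ has locally constant dimension.

We use the following result of \cite{ZL} in the form given in \cite{BR}. Along a trajectory in $\cA^0$ there is a Darboux frame $e_{ai},f_{ai}$, where $1\leq a\leq m$ and $1\leq i\leq n_a$, such that the $e_{ai}$ are vertical and
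\begin{equation}\label{ZL}
\dot e_{a1}=-f_{a1},\qquad \dot e_{ai}=e_{a,i-1}\quad (i\geq2),\qquad \dot f_{ai}=\sum_{b,j}R_{ai,bj}e_{bj}-f_{a,i+1}.
\end{equation}
Terms whose second index exceeds $n_a$ are zero. The symmetric matrix $R$ satisfies normalization conditions, of which we need only
\begin{equation}\label{normal}
R_{b1,ai}=0\quad\text{if } n_b=1 \text{ and } i\leq n_a-2.
\end{equation}
The span $\cH$ of the $f_{ai}$ does not depend on the normalized frame. It is a smooth Lagrangian distribution on $\cA^0$, complementary to $V$ and invariant under positive dilations of the fibres. This is {\it the canonical connection}.

If a curve $\lambda:[0,1]\to\cA^0$ is tangent to $\cH$, we say that $u(\lambda(1))$ is obtained from $u(\lambda(0))$ by parallel transport. The classes of the equivalence relation on $D$ generated in this way are the {\it holonomy orbits}. For $D=TM$, their intersections with a tangent space are the orbits of the usual holonomy group.

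A {\it Lagrangian} is a smooth function $F$, positively homogeneous of degree two, on an open conic set $\cO\subset D\setminus0$. We also write $F$ for the function $F\circ u$ on $u^{-1}(\cO)$, and we put $\cA_F=\cA\cap u^{-1}(\cO)$. The fibrewise gradient and Hessian of $F$ are denoted by
$$w=w(u)\in D_x,\qquad S=S(u):D_x\to D_x.$$
Thus $\pi_*\vec F=w$. We call $F$ {\it parallel} if $dF(\cH)=0$. For $\cO=D\setminus0$ this means that $F$ is constant on the holonomy orbits.

A 1-form $\alpha$ on $T^*M$ is {\it semibasic} if it vanishes on $V$. Then $\alpha_\lambda=\Phi(\lambda)\circ\pi_*$ for a covector $\Phi(\lambda)$ at $\pi(\lambda)$. For such forms consider the equation
\begin{equation}\label{main}
\cL_{\vec h}\alpha=dF.
\end{equation}
It says that $\vec h(\alpha(Z))=\alpha(\dot Z)+ZF$ for all $Z$, so it also makes sense along a single trajectory. Let $X_a$ be a local orthonormal frame of $D$ and $u=\sum u_aX_a$. Taking for $Z$ a vertical field, or a lift of a field $Y$ on $M$ with $Zu_a=0$, we rewrite \eqref{main} as
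\begin{equation}\label{EL}
u(\Phi)=w,\qquad \vec h(\Phi(Y))=\sum_au_a\Phi([X_a,Y])+YF.
\end{equation}
Here $YF$ is computed with the $u_a$ fixed. For $F=h$, the solution is $\Phi(\lambda)=\lambda$.

Equations \eqref{EL} are the Lagrange multiplier rule for $\int F(\dot\gamma)dt$ on horizontal curves with fixed end-points. Accordingly, a horizontal curve with velocity $u$ is {\it an extremal} of $F$ if there are a constant $c$ and a covector field $\Phi$ along it, not both zero, that satisfy \eqref{EL} with $cF$ in place of $F$ and $d/dt$ in place of $\vec h$.

\begin{prop}\label{propPar}
For a Lagrangian $F$ the following conditions are equivalent:
\begin{itemize}
\item[1.] $F$ is parallel;
\item[2.] equation \eqref{main} has a smooth semibasic solution on $\cA_F$;
\item[3.] there is an open set $W\subset\cA_F$, with $u(W)$ dense in $\cO$, such that \eqref{main} has a semibasic solution along a short trajectory through each point of $W$.
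\end{itemize}
These conditions hold as soon as $dF(\cH)=0$ on an open set $W\subset\cA^0\cap\cA_F$ with $u(W)$ dense in $\cO$.
\end{prop}

{\bf Proof.} Assume 3. In canonical coordinates put $Z_{jk}=(\ad\vec h)^k\partial_{p_j}$, $z_{j0}=0$ and $z_{j,k+1}=\vec hz_{jk}-Z_{jk}F$. By induction, a semibasic solution along a trajectory satisfies
\begin{equation}\label{system}
\alpha(Z_{jk})=z_{jk},\qquad 1\leq j\leq n,\quad k\geq0.
\end{equation}
On $\cA_F$ this linear system has rank $2n$. The minors of order $2n+1$ of its augmented matrix vanish on $W$, and they are polynomial on each affine space $\lambda+D^\bot$. Hence they vanish on $u^{-1}(\cO)$. So \eqref{system} has a unique solution on $\cA_F$. It is smooth and semibasic, and $\cL_{\vec h}\alpha-dF$ annihilates all $Z_{jk}$. This gives 2.

Assume 2. By \eqref{EL} and homogeneity, $\alpha(\vec h)=2F$. Therefore $\iota_{\vec h}d\alpha=-dF$, and
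\begin{equation}\label{integral}
\vec hF=0,\qquad [\vec h,\vec F]=0.
\end{equation}
Let $e=\sum v_{ai}e_{ai}$ be the vertical field with $\iota_e\sigma=\alpha$. Equation \eqref{main} means $\dot e=-\vec F$, so $\ddot e=0$. With $y_{ai}=\dot v_{ai}+v_{a,i+1}$, formulas \eqref{ZL} give
$$\dot e=\sum y_{ai}e_{ai}-\sum v_{a1}f_{a1},$$
and $\ddot e=0$ becomes
$$v_{a1}=0\ \ (n_a\geq2),\qquad y_{a1}+\dot v_{a1}=0,\qquad \dot y_{ai}+y_{a,i+1}=\sum_bv_{b1}R_{b1,ai}.$$
If $n_a=1$, then $y_{a1}=\dot v_{a1}$, so $y_{a1}=0$. If $n_a\geq2$, then \eqref{normal} yields $y_{a1}=\dots=y_{a,n_a-1}=0$. Hence all $v_{ai}$ with this $a$ vanish, and $y_{an_a}=0$. Thus $\vec F\in\cH$. Since $\cH$ is Lagrangian, we obtain 1. The case $F=h$ shows that $\vec h\in\cH$ and $dh(\cH)=0$.

Finally, suppose that $dF(\cH)=0$ on an open set $W$. Then $\vec F\in\cH$ and \eqref{integral} hold on $W$. The vectors $\pi_*f_{a1}$ span $D$, so $\vec F=\sum c_af_{a1}$. By \eqref{ZL} and \eqref{integral}, the $c_a$ are constant along trajectories. The field $e=\sum c_ae_{a1}$ then satisfies $\dot e=-\vec F$, which gives 3. \qed

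System \eqref{system} with $F=0$ shows that an $\vec h$-invariant semibasic form vanishes at ample covectors. In particular, $c\neq0$ for an extremal that is a geodesic with ample initial covector. Consequently, {\it $F$ is parallel if all sufficiently short arcs of normal geodesics are its extremals.}

\section{The operator $A$}\label{secA}

Let $F$ be parallel, and let $\alpha$ and $\Phi$ be as above. Define a field of endomorphisms $A$ on $\cA_F$ by $d\alpha=\sigma(A\cdot,\cdot)$. It is symmetric with respect to $\sigma$. Let $B:T^*_xM\to T^*_xM$ be the fibrewise derivative of $\Phi$. Since $d\alpha(v,Z)=(Bv)(\pi_*Z)$ for vertical $v$, we have
\begin{equation}\label{AB}
A|_V=B,\qquad \pi_*A=B^*\pi_*,\qquad u(Bv)=Su(v),\qquad B^*|_D=S.
\end{equation}

\begin{lem}\label{lemInv}
The flows of $\vec h$ and $\vec F$ preserve $A$.
\end{lem}

{\bf Proof.} For $\vec h$ this follows from \eqref{main}. The function $\alpha(\vec F)=|w|^2$ is $\vec h$-invariant by \eqref{main} and \eqref{integral}. Hence so is the form $\iota_{\vec F}d\alpha+\frac12d|w|^2$. By \eqref{AB}, this form is semibasic, so it is zero. Thus $\cL_{\vec F}d\alpha=0$. \qed

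The eigenvalues of $S$ are eigenvalues of $A$. Therefore each continuous eigenvalue of $S$ is constant along both flows.

\begin{lem}\label{lemDiag}
The operator $B$ is diagonalizable over $\Real$. In particular, each eigenvector of $S$ has the form $u(v)$, where $v$ is an eigenvector of $B$ with the same eigenvalue.
\end{lem}

{\bf Proof.} Let $\lambda$ be ample, and let $V(t)\subset T_\lambda T^*M$ be the pull-back of the vertical space by $e^{t\vec h}$. Choose a Lagrangian complement $C$ to $V(0)$. For small $t$, the space $V(t)$ is the graph of a map $T_t:V(0)\to C$, and $Q_t(v,v')=\sigma(T_tv,v')$ is a symmetric form.

Put $v(t)=v+T_tv$. By \eqref{vert},
$$\frac d{dt}Q_t(v,v)=\sigma(\dot v(t),v(t))=\big|u\big(e^{t\vec h}_*v(t)\big)\big|^2\geq0.$$
Suppose that $Q_t(v,v)=0$ for some $t>0$. Then \eqref{vert} gives $\dot v(s)\in V(s)\cap C=0$ for $0\leq s\leq t$. So $v$ lies in all these $V(s)$ and is $\sigma$-orthogonal to them. Ampleness implies $v=0$. Thus $Q_t$ is positive definite, and
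\begin{equation}\label{nonconj}
V(t)\cap V(0)=0\quad\text{for small } t>0.
\end{equation}

Now repeat the construction with $C=V(t_1)$ for a small $t_1>0$. By Lemma \ref{lemInv}, $A$ preserves every $V(t)$, so it commutes with $T_t$. Hence $B$ is symmetric with respect to $Q_t$. \qed

For $\eta\in D_x^\bot$ define $J_\eta\in\so(D_x)$ by $g(J_\eta X,Y)=\eta([X,Y])$. These operators form a vector space $\fj=\fj_x$. Given $u\in\cO_x$ and an eigenvalue $\nu$ of $S(u)$, let $D_\nu$ be the eigenspace and put
$$\fj_\nu=\fj_\nu(u)=\{J\in\fj\,|\,J(w-\nu u)=0\}.$$

\begin{lem}\label{lemLevi}
Each $J\in\fj$ annihilates $F$, i.e., $g(w,Ju)=0$. Moreover, $Jw=SJu$, so that $\fj_\nu=\{J\in\fj\,|\,Ju\in D_\nu\}$. If $u=u(\lambda)$ for an ample $\lambda$, then $\fj=\sum_\nu\fj_\nu$.
\end{lem}

{\bf Proof.} The derivative of $\vec hu_b=\sum u_a\lambda([X_a,X_b])$ in a vertical direction $\eta\in D^\bot$ is $(J_\eta u)_b$. Differentiating $\vec hF=0$ in this direction, we get $g(w,J_\eta u)=0$. One more differentiation, with respect to $u$, gives $J_\eta w=SJ_\eta u$.

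Differentiating \eqref{EL} with $Y=X_b$ in the direction $\eta$, we obtain $SJ_\eta u=J_{B\eta}u$. The space $D^\bot$ is $B$-invariant, so it is spanned by eigenvectors of $B$. For an eigenvector $\eta$, the vector $J_\eta u$ lies in an eigenspace of $S$. \qed

We call a subspace $U\subset D_x$ of dimension at least two {\it round} if $\so(U)$ annihilates $F|_{\cO_x}$. Equivalently, the projections to $U$ satisfy $w_U=\nu_Uu_U$ whenever $u_U\neq0$. The function $\nu_U$ is then smooth and annihilated by $\so(U)$, and $S=\nu_U$ on $\so(U)u=U\cap u^\bot$. The unique maximal round subspace containing $U$ is
\begin{equation}\label{max}
\{Y\in D_x\,|\,g(w-\nu_Uu,Y)=0\text{ for all } u\in\cO_x \text{ with } u_U\neq0\}.
\end{equation}

\begin{lem}\label{lemRound}
Distinct maximal round subspaces $U$, $U'$ are orthogonal.
\end{lem}

{\bf Proof.} By \eqref{max}, $\nu_U\neq\nu_{U'}$ on an open set. Let $I\in\so(U)$ and $I'\in\so(U')$ have rank two. Then $g(Iu,I'u)=0$ on that set, so $II'+I'I=0$. Hence $I'$ preserves the image of $I$. On this plane $I'$ is a multiple of $I$ that anticommutes with $I$, so it is zero. Thus the images of $I$ and $I'$ are orthogonal. \qed

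\section{Carnot groups}\label{secCarnot}

Let $G$ be a Carnot group with Lie algebra $\fn=\fn_1\oplus\fn_2\oplus\cdots$, endowed with the left-invariant sub-Riemannian structure given by a scalar product on $\fn_1$. Let $F$ be a left-invariant parallel Lagrangian. We view it as a function on an open cone in $\fn_1$. For an endomorphism $J$ of $\fn_1$, denote by $J_{\gamma\beta}:D_\beta\to D_\gamma$ its blocks with respect to the eigenspaces of $S$.

\begin{prop}\label{propBlocks}
Suppose that the eigenvalues of $S$ have constant multiplicities near $u_*$, and let $J\in\fj_\nu(u_*)$. Then $J_{\gamma\beta}=0$ whenever $\beta,\gamma,\nu$ are pairwise distinct eigenvalues of $S(u_*)$.
\end{prop}

{\bf Proof.} Fix an eigenvalue $\beta\neq\nu$. It extends to a smooth eigenvalue near $u_*$, with a smooth eigenprojector $p_0$.

{\it Step 1: a Lax equation.} Let $\lambda\in T^*_eG$ be ample with $u(\lambda)$ close to $u_*$. Consider, for small $t$ and $s$, the surface
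$$x(t,s)=\pi\big(e^{t\vec h+s\vec F}\lambda\big),\qquad x^{-1}x_t=u,\quad x^{-1}x_s=w.$$
The subscripts $t,s$ denote derivatives. Identify the tangent spaces of $G$ with $\fn$ by right translations. Then the left-invariant horizontal field $y\in\fn_1$ is represented by $by$, where $b=\Ad_x|_{\fn_1}$. Lemma \ref{lemLevi} gives $[u,w]=0$, and differentiation in $u$ gives $[w,y]=[u,Sy]$. Hence
\begin{equation}\label{bs}
b_s=b_tS.
\end{equation}

Let $\xi$ be a vector field along the lifted surface that is invariant under both flows. Its projection $Y=\pi_*\xi$ is the variation field of a family of such surfaces. If $\delta u$ denotes the variation of $u$, then
\begin{equation}\label{var}
Y_t=b\,\delta u,\qquad Y_s=bS\,\delta u.
\end{equation}
Left translations show that every constant $Y\in\fn$ arises in this way.

Let $P(t,s)$ be the eigenprojector of $B^*$ for the eigenvalue $\beta$. By Lemmas \ref{lemInv} and \ref{lemDiag}, it is a polynomial in $B^*$ with constant coefficients. Applying the same polynomial in $A$ to $\xi$, we see that $PY$ is again a variation field. From \eqref{var} and \eqref{AB} we get a map $a(t,s):\fn\to\fn_1$ such that
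\begin{equation}\label{Pab}
P_t=ba,\qquad P_s=bSa,\qquad Pb=bp_0,\qquad P^2=P.
\end{equation}

Replace all functions by their Taylor series at $t=s=0$. We work with formal pseudo-differential operators in $\partial=\partial/\partial t$ whose coefficients are matrices over $\Real[[t,s]]$. Put
$$\cB=\partial^{-1}\circ b,\qquad \cS=\partial\circ S,\qquad \cP=p_0+a\cB=\sum_{j\geq0}p_j\partial^{-j}.$$
By \eqref{Pab}, $\partial\circ P\cB=b\cP$. Together with \eqref{bs} this gives
$$P\cB=\cB\cP,\qquad \cB_s=bS-\cB\cS.$$
Differentiate the first identity in $s$, and use $P_s\cB+PbS=bS\cP$. The result is $\cB\cP_s=\cB[\cS,\cP]$. Since $b$ is injective, $\cB$ may be cancelled on the left. Thus
\begin{equation}\label{Lax}
\cP^2=\cP,\qquad \cP_s=[\cS,\cP].
\end{equation}

Let $\res$ denote the coefficient of $\partial^{-1}$ at $t=s=0$. Let $\mathcal X$ be a row and $\mathcal Y$ a column of differential operators. Write $\mathcal X\circ a=a'+\mathcal X'\partial$ and $b\mathcal Y=b'+\partial\circ\mathcal Y'$, with $a',b'$ of order zero and $\mathcal X',\mathcal Y'$ differential. Then $\res(\mathcal X\cP\mathcal Y)=a'(0,0)\,b'(0,0)$, where $b'(0,0)\in\fn$. Consequently,
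\begin{equation}\label{rank}
\text{the bilinear form } (\mathcal X,\mathcal Y)\mapsto\res(\mathcal X\cP\mathcal Y) \text{ has rank at most }\dim\fn.
\end{equation}

{\it Step 2: passage to a helix.} For $j\geq1$, equations \eqref{Lax} express
$$p_0p_j+p_jp_0-p_j\qquad\text{and}\qquad[S,p_j]$$
as polynomials in $S,p_0,\dots,p_{j-1}$ and their derivatives. The linear map $p\mapsto(p_0p+pp_0-p,[S,p])$ is injective. Indeed, an element of its kernel commutes with $p_0$, so $(2p_0-1)p=0$. Hence this map has a left inverse that is smooth in $u$ near $u_*$.

Write $J=J_\eta$ with $\eta\in\fn_2^*$, and let $\lambda_*\in\fn^*$ have the components $(u_*,\eta,0,\dots,0)$. This covector need not be ample, but it is a limit of ample ones. Along an approximating sequence, the Taylor coefficients of $S$ and $p_0$ converge to those for the surface through $\lambda_*$. By the above recursion, the Taylor coefficients of all $p_j$ converge too. The limit, again denoted by $\cP$, satisfies \eqref{Lax} and \eqref{rank}.

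On the surface through $\lambda_*$, the component $\eta$ is constant, $u_t=Ju$ and $u_s=Jw$. Since $J$ annihilates $F$ and $J\in\fj_\nu(u_*)$, we get
$$u=ku_*,\qquad S=kS_*k^{-1},\qquad\text{where } k=e^{(t+\nu s)J},\quad S_*=S(u_*).$$
The idempotent $\tilde\cP=k^{-1}\cP\circ k$ has the constant leading coefficient $p_0(u_*)$ and satisfies
$$\tilde\cP_s=[S_*\partial+Z,\tilde\cP],\qquad Z=J(S_*-\nu).$$
The same recursion shows that all its coefficients are constant. So $\tilde\cP=q(\partial)$, where $q(\zeta)=\sum_{j\geq0}q_j\zeta^{-j}$ is an idempotent commuting with $T(\zeta)=\zeta S_*+Z$.

Property \eqref{rank} also holds for $\tilde\cP$. Hence the block Hankel matrix $(q_{i+j+1})_{i,j\geq0}$ has finite rank. By Kronecker's theorem, $q(\zeta)$ is a rational function.

{\it Step 3: a trace computation.} Away from the poles of $q$, the value of $\rho(\zeta)=\tr(qT)$ is a sum of eigenvalues of $T(\zeta)$. So the rational function $\rho$ is locally bounded on $\mathbb C$, and it is a polynomial. From $q^2=q$ we get $qq'q=(1-q)q'(1-q)=0$, whence $\tr(q'T)=0$. Therefore $\tr(qZ)=\rho-\zeta\rho'$ is a polynomial, and $\tr(q_1Z)=0$.

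The relations $q_0q_1+q_1q_0=q_1$ and $[S_*,q_1]+[Z,q_0]=0$ show that the only possibly non-zero blocks of $q_1$ are
$$(q_1)_{\gamma\beta}=\frac{Z_{\gamma\beta}}{\beta-\gamma},\qquad (q_1)_{\beta\gamma}=\frac{Z_{\beta\gamma}}{\beta-\gamma},\qquad\gamma\neq\beta.$$
Since $J$ is skew-symmetric, $\tr(Z_{\beta\gamma}Z_{\gamma\beta})=-(\beta-\nu)(\gamma-\nu)|J_{\gamma\beta}|^2$. With $\kappa_\gamma=(\gamma-\nu)^{-1}$, the equality $\tr(q_1Z)=0$ takes the form
$$\sum_{\gamma\neq\beta,\nu}\frac{|J_{\gamma\beta}|^2}{\kappa_\beta-\kappa_\gamma}=0.$$
Multiply by $\kappa_\beta$ and sum over all $\beta\neq\nu$. The terms $(\beta,\gamma)$ and $(\gamma,\beta)$ add up to $|J_{\gamma\beta}|^2$. Hence all these blocks vanish. \qed

We return to an arbitrary sub-Riemannian manifold. A point is {\it regular} if the growth vector of $D$ is constant near it. Such points form a dense open set. Since $\fj_x\subset\so(D_x)$, the space $D_x$ is the orthogonal sum of its isotypic components with respect to the Lie algebra generated by $\fj_x$. A component is {\it non-trivial} if $\fj_x$ does not annihilate it.

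\begin{prop}\label{propRound}
Let $F$ be a parallel Lagrangian, and let $x$ be a regular point with $\cO_x\neq\emptyset$. Then each non-trivial isotypic component of $D_x$ is round.
\end{prop}

{\bf Proof.} Let $\delta_\epsilon$ be the dilations in privileged coordinates at $x$. As $\epsilon\to0$, the fields $\epsilon(\delta_{1/\epsilon})_*X_a$ converge in $C^\infty_{\rm loc}$ to a left-invariant horizontal frame on a Carnot group with the same space $\fj$, see \cite[Chapter 10]{ABB}. The Lagrangians $F(\delta_\epsilon y,u)$, written in these frames, are parallel for the rescaled structures and converge to $F(x,u)$. The vanishing of the minors of order $2n+1$ of \eqref{system} passes to the limit, so the limit Lagrangian is parallel. We may therefore assume that $M=G$ and that $F$ is left-invariant.

Consider the vectors $u$ that come from ample covectors, and near which the multiplicities of the eigenvalues and the dimensions of the spaces $\fj_\nu$ are constant. They form a dense open subset $O$ of $\cO_x$. For $u\in O$ put $U_\nu=\fj_\nu u\subset D_\nu$. By Lemma \ref{lemLevi}, $\fj u=\bigoplus U_\nu$. We claim that
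\begin{equation}\label{jU}
\fj_\beta U_\nu\subset U_\nu\quad\text{for }\beta\neq\nu.
\end{equation}
Extend $J\in\fj_\beta$ to a smooth local section of $\fj_\beta$, and differentiate $J(w-\beta u)=0$ in a direction $y\in U_\nu$. Since $\fj$ annihilates $F$, we have $d\beta(y)=0$. Hence
$$(\nu-\beta)Jy\in\fj(w-\beta u)=(S-\beta)\fj u=\bigoplus_{\gamma\neq\beta}U_\gamma.$$
By Proposition \ref{propBlocks}, $Jy$ has no component in $D_\gamma$ for $\gamma\neq\beta,\nu$. This proves \eqref{jU}.

Fix $u\in O$ and $\nu$, and put $\psi=w-\nu u$. Let $K$ be the connected Lie subgroup of $\SO(\fn_1)$ whose Lie algebra is generated by $\fj_\nu$. It fixes $\psi$. For $k\in K$ near the identity, we have $ku\in O$, $S(ku)=kSk^{-1}$ and $w(ku)-\nu ku=\psi$. In particular, $\fj_\nu(ku)=\fj_\nu$.

The subspace
$$L=\operatorname{span}\{Jku\,|\,J\in\fj_\nu,\ k\in K\}$$
is $\fj_\nu$-invariant. By analyticity, it is spanned by the spaces $U_\nu(ku)$ with $k$ near the identity. Applying \eqref{jU} and Lemma \ref{lemLevi} at the points $ku$, we conclude that $L$ is $\fj$-invariant.

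If an endomorphism $\phi$ commutes with $\fj$, then $g(\psi,\phi Jy)=-g(J\psi,\phi y)=0$ for $J\in\fj_\nu$. So $\psi$ is orthogonal to all the spaces $\phi(L)$. Since $L$ is a submodule, their sum contains every isotypic component to which $L$ projects non-trivially.

Now let $I$ be a non-trivial isotypic component with $u_I\neq0$. Then $\fj u_I\neq0$, so some $U_\nu$ projects non-trivially to $I$. For this $\nu$ we obtain $w_I=\nu u_I$. As $O$ is dense, $I$ is round. \qed

\section{Decomposition}\label{secDec}

\begin{prop}\label{propDec}
Let $F$ be a parallel Lagrangian with $\cO_x\neq\emptyset$ for all $x$. Suppose that there is a smooth orthogonal decomposition $D=D^0\oplus D^1\oplus\cdots\oplus D^r$ such that, at each point, $D^1,\dots,D^r$ are maximal round subspaces and
\begin{equation}\label{Levi}
\fj\subset\so(D^1)\oplus\cdots\oplus\so(D^r).
\end{equation}
Then each point has a neighbourhood isometric to $M_0\times M_1\times\cdots\times M_r$, where $D^i$ is the horizontal distribution of $M_i$, and $M_0$ is Riemannian or a point. Moreover, there is a rigging whose Schouten connection preserves $F$ and all $D^i$, and induces on $D^0$ the pull-back of the Levi-Civita connection of $M_0$.
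\end{prop}

{\bf Proof.} For $i\geq1$, let $\nu_i=\nu_{D^i}$, let $u^i$ be the component of $u$ in $D^i$, and let $\cE^i$ be the Lie algebra generated by $\Gamma(D^i)$. Denote by $E^i_x$ the space of its values at $x$. We consider covectors $\lambda\in\cA_F$ with $u^1,\dots,u^r\neq0$.

{\it Step 1.} We show that
\begin{equation}\label{PhiE}
\Phi(\lambda)|_{E^i}=\nu_i\lambda|_{E^i}.
\end{equation}
Put $\Psi=\Phi-\nu_i\lambda$, and use an orthonormal frame adapted to the decomposition. Since $\Psi$ annihilates $D^i$, it suffices to prove the following: if $\Psi(Y)\equiv0$ for a local field $Y$, then $\psi_a=\Psi([X_a,Y])$ vanishes for all $X_a\in D^i$.

As $\vec h\nu_i=0$, equation \eqref{EL} gives
$$\sum_{a=1}^mu_a\psi_a+YF=0.$$
Let $0\neq y\in D^i\cap u^\bot$. By Lemma \ref{lemDiag}, there is a vertical vector $v$ with $u(v)=y$ and $Bv=\nu_iv$. The functions $\nu_i$ and $YF$ are annihilated by $\so(D^i)$, so $v(\nu_i)=v(YF)=0$. Consequently, the derivative of $\Psi$ along $v$ is zero, and $v(\psi_a)=0$ for all $a$.

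Applying $v$ to the displayed equation, we get $\sum y_a\psi_a=0$. Since $y$ is arbitrary, there is a smooth function $c$ with $\psi_a=cu_a$ for $X_a\in D^i$. Applying $v$ once more gives $v(c)u^i+cy=0$. Thus $c=0$, and \eqref{PhiE} follows.

{\it Step 2.} Suppose that $Y_i\in E^i_x$ and $\sum_{i\geq1}Y_i\in D_x$. Differentiating \eqref{PhiE} along $\eta\in D^\bot$, we get $(B\eta)(Y_i)=\nu_i\eta(Y_i)$. Since $B\eta\in D^\bot$, it follows that $\sum\nu_i(\lambda)Y_i\in D_x$. This operation may be repeated with different $\lambda$, and by \eqref{max} the functions $\nu_i$ on the fibre are pairwise distinct. Hence each $Y_i$ lies in $D_x$. Now \eqref{PhiE} and \eqref{max} give $Y_i\in D^i_x$. So the sum $D^0+E^1+\cdots+E^r$ is direct.

By \eqref{Levi}, $[\Gamma(D^i),\Gamma(D^j)]\subset\Gamma(D)$ if $i\neq j$ or $i=j=0$. Hence $\cE^i+\Gamma(D)$ is preserved by $\ad\Gamma(D^i)$, and thus by $\ad\cE^i$. It follows that $\Gamma(D)+\sum\cE^i$ is preserved by $\ad\Gamma(D)$. Since $D$ is bracket-generating,
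$$TM=D^0\oplus E^1\oplus\cdots\oplus E^r.$$
The dimensions of the $E^i_x$ are lower semicontinuous and have constant sum. So the $E^i$ are smooth involutive distributions.

{\it Step 3.} Choose a complement to $D^i$ in each $E^i$. Let $D'$ be their sum, and let $\nabla$ be its Schouten connection. Formulas \eqref{PhiE} and $u(\Phi)=w$ extend $\Phi$ smoothly to all $\lambda\in u^{-1}(\cO)$ with $u^1,\dots,u^r\neq0$. By continuity, \eqref{EL} remains valid.

Fix $x$ and an orthonormal frame with $\nabla X_a=0$ at $x$. Then $[X_a,X_b]_x\in D'_x$. If $\lambda$ annihilates $D'_x$, then so does $\Phi(\lambda)$. At such covectors, \eqref{EL} with $Y=X_b$ and \eqref{integral} read
$$\sum_au_aX_a\frac{\partial F}{\partial u_b}=X_bF,\qquad \sum_au_aX_aF=0.$$
Differentiating the second equality in $u_b$ and comparing with the first, we get $X_bF=0$ at $x$. Thus $\nabla$ preserves $F$.

It follows that $\nabla$ preserves $w$, $S$ and the eigenvalues $\nu_i$. Let $Y\in\Gamma(D^i)$, $i\geq1$. Differentiating $g(w-\nu_iu,Y)=0$, we get $g(w-\nu_iu,\nabla_XY)=0$. By \eqref{max}, $D^i$ is parallel. Hence $D^0$ is parallel too.

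{\it Step 4.} Let $X\in\Gamma(D^i)$ and $Y\in\Gamma(D^j)$, where $i\neq j$ or $i=j=0$. By \eqref{torsion} and \eqref{Levi},
\begin{equation}\label{bracket}
[X,Y]=\nabla_XY-\nabla_YX\in\Gamma(D^i+D^j).
\end{equation}
In particular, $E^0=D^0$ is involutive. Put $\cE^0=\Gamma(D^0)$. As in Step 2, $\ad\cE^i$ preserves $\cE^i+\Gamma(D^j)$. It follows that $\ad\Gamma(D^j)$, and hence $\ad\cE^j$, preserves $\cE^i+\cE^j$. Thus all sums of the $E^i$ are involutive, and locally $M=M_0\times\cdots\times M_r$ with $TM_i=E^i$.

If $X$ is lifted from $M_i$ and $j\neq i$, then $[X,\Gamma(D^j)]$ lies in $E^j\cap(E^i+D^j)=D^j$. So $D^j$ comes from a distribution on $M_j$. For horizontal fields $X$, $Y$ lifted from different factors, \eqref{bracket} gives $\nabla_XY=0$, and hence $Xg(Y,Y)=0$. Since each $D^i$ is bracket-generating on $M_i$, the metric is a product. Along $M_0$, the connection on $D^0$ is metric and torsion-free. \qed

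\section{Classification}\label{secClassif}

\begin{theorem}\label{thTrans}
Let $(M,D,g)$ be a sub-Riemannian manifold with $D\neq TM$. Suppose that no open subset of $M$ is a product. Then the unit sphere bundle of $D$ contains a dense open set, each point of which is an interior point of its holonomy orbit.
\end{theorem}

{\bf Proof.} On $\Sigma=\cA^0\cap\{|u|=1\}$ consider the Lie algebra generated by the sections of $\cH$ and the vertical fields with values in $D^\bot$. If it spans $T_\lambda\Sigma$, then Chow's theorem shows that $u(\lambda)$ is an interior point of its orbit. It is enough to prove that such $\lambda$ are dense.

Suppose not. Then the Lie algebra has constant rank less than $\dim\Sigma$ on an open set. By the Frobenius theorem, it has a local first integral $F$ with $dF\neq0$. Locally $F$ is a function of $u$. Extend it by homogeneity of degree two. By Proposition \ref{propPar}, we get a parallel Lagrangian. Since $dF|_\Sigma\neq0$ and $dF(\cH)=0$, the vectors $w$ and $u$ are not proportional.

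Shrink the domain so that it has the form $M'\times O$ in an orthonormal frame, with $M'$ consisting of regular points. After shrinking $M'$, we may assume that the following spaces have constant dimension: $\fj_x$, its common kernel, its commutant, and the space of symmetric central elements of the commutant. The last space is spanned by the isotypic projectors. Hence the isotypic components are smooth distributions.

By Proposition \ref{propRound}, the non-trivial components are round. Each of them lies in a maximal round subspace \eqref{max}, which is the orthogonal complement of a family of smooth sections. Shrinking $M'$ once more makes these subspaces smooth. By Lemma \ref{lemRound}, Proposition \ref{propDec} applies. Here $r\geq1$ because $D\neq TM$, and $D^1\neq D$ because $w$ is not proportional to $u$. So an open subset of $M$ is a product, a contradiction. \qed

\begin{rem}
On a product the lengths of the components of a vector are holonomy invariants, so products must be excluded. The theorem asserts local transitivity; we do not claim that there is only one orbit with interior points. For globally defined invariants, the next theorem gives the complete answer at every point.
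\end{rem}

\begin{theorem}\label{thClass}
Let $(M,D,g)$ be a sub-Riemannian manifold, and let $F$ be a Lagrangian defined on $D\setminus0$. The following conditions are equivalent:
\begin{itemize}
\item[1.] $F$ is constant on the holonomy orbits;
\item[2.] every normal geodesic is an extremal of $F$;
\item[3.] each point has a neighbourhood isometric to $M_0\times M_1\times\cdots\times M_r$, $r\geq0$, where $M_0$ is Riemannian or a point, and
\begin{equation}\label{form}
F(u)=\varphi(u^0,|u^1|,\dots,|u^r|).
\end{equation}
Here $u^i$ is the component tangent to $M_i$, and $\varphi$ is a function on $TM_0\times[0,\infty)^r$ invariant under the Levi-Civita parallel transport of $M_0$.
\end{itemize}
If $M$ is complete and simply connected, then the neighbourhood in condition 3 may be taken to be $M$.
\end{theorem}

The global statement requires the following lemma.

\begin{lem}\label{lemGlobal}
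Let $M$ be complete and simply connected. Suppose that it carries two complementary foliations such that each point has a neighbourhood which is the sub-Riemannian product of two plaques. Then $M$ is the product of two leaves.
\end{lem}

{\bf Proof.} We begin with two observations. First, the proof of Chow's theorem joins a given point to all nearby points $y$ by piecewise smooth horizontal curves that depend continuously on $y$. Hence a local homeomorphism from a Hausdorff space to a sub-Riemannian manifold is a covering, provided that all piecewise smooth horizontal curves lift with any initial point.

Second, smooth local isometries with the same 1-jet at $x$ agree near $x$. Indeed, they agree along short normal geodesics from $x$. By \eqref{nonconj}, one of these ends at a point $y$ that is not conjugate to $x$. So they agree near $y$, and, by the same argument, near $x$. Thus the \'etale space of germs of local isometries is Hausdorff.

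Let $M_1$, $M_2$ be the universal covers of the leaves through a point $o$. They are complete. A product chart at $o$ gives a germ of an isometry $M_1\times M_2\to M$. Let $(\gamma_1,\gamma_2)$ be a piecewise smooth horizontal curve starting at the base point. We continue the germ over the square $(t,s)\mapsto(\gamma_1(t),\gamma_2(s))$.

On the two initial sides, the continuation is given by the covering maps and the holonomy of the foliations. All images must lie in the compact ball about $o$ whose radius is the sum of the lengths of $\gamma_1$ and $\gamma_2$. So we may divide the square into cells so small that the images of two adjacent sides of any cell lie in one product chart. In this chart the germs have the form $(\phi_1,\phi_2)$, and their continuations along the two sides give a continuation over the cell. Proceeding cell by cell, we cover the square.

The germs obtained along horizontal curves therefore form a connected covering of $M_1\times M_2$. They define a local isometry $M_1\times M_2\to M$. By completeness, this map lifts horizontal curves. Hence it is a covering, and so an isometry. \qed

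{\bf Proof of Theorem \ref{thClass}.} The implication $2\Rightarrow1$ was noted after Proposition \ref{propPar}.

Assume 1. In a local orthonormal frame, let $K_x\subset\Or(m)$ be the stabilizer of $F_x$. Let $F^l_x$ be the projection of $F_x|_{S^{m-1}}$ to the spherical harmonics of degree at most $l$. By the descending chain condition for compact Lie groups, the stabilizer of $F_x^l$ equals $K_x$ for large $l$. By the slice theorem, the frame may then be changed smoothly so that $K_y\subset K_x$ for all $y$ near $x$.

Call $x$ {\it good} if in some frame $K_y=K_x$ for all $y$ near $x$. Every non-empty open set contains a good point: take $K_x$ of least dimension and, subject to this, with the fewest components. Near a good point, the maximal round subspaces $D^1,\dots,D^r$ are constant in the frame. They are mutually orthogonal by Lemma \ref{lemRound}. Inclusion \eqref{Levi} holds at regular points by Proposition \ref{propRound}, and at the other points by continuity. Thus Proposition \ref{propDec} applies and gives \eqref{form} near each good point.

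In particular, the isometry class of $F_x$ is locally constant on a dense open set. Each $\Or(m)$-invariant polynomial in $F^l_x$ is a smooth function on $M$, so it is constant. Such polynomials separate the orbits. Hence all the groups $K_x$ are conjugate, and every point is good. This proves 3, with a decomposition determined by $F$ up to the order of $D^1,\dots,D^r$. If $M$ is simply connected, these distributions may be numbered globally. If $M$ is also complete, repeated application of Lemma \ref{lemGlobal} makes the decomposition global.

Assume 3. Along a normal geodesic with covector $(\lambda_0,\dots,\lambda_r)$, the vector $u^0$ is parallel and the lengths $|u^i|$ are constant. Hence $w^0$ is parallel, and $w^i=\nu_iu^i$ with constants $\nu_i$ for $i\geq1$. We put $\nu_i=0$ if $u^i=0$. The covector
$$\Phi=(g(w^0,\cdot),\nu_1\lambda_1,\dots,\nu_r\lambda_r)$$
satisfies \eqref{EL}. To check this, use frames lifted from the factors, with the frame on $M_0$ parallel at the given point. Thus short geodesics are extremals, and 1 holds. Using now the decomposition determined by $F$, the same formula defines $\Phi$ along the whole geodesic. This proves 2. \qed

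\section{Consequences and examples}\label{secEx}

\subsection{The Berger--Simons alternative}

\begin{cor}\label{corBS}
Suppose that $D\setminus0$ carries a holonomy invariant Lagrangian that is not a constant multiple of $|u|^2$. Then either each point of $M$ has a neighbourhood that is a product, or $D=TM$ and $g$ is an irreducible locally symmetric metric of rank at least two.
\end{cor}

{\bf Proof.} For $D=TM$, this is the content of the theorems of de~Rham and Berger--Simons. Let $D\neq TM$. The ranks in the decomposition determined by $F$ do not depend on the point, and $r\geq1$. If $D^1=D$, then \eqref{form} gives $F=c|u|^2$ with a constant $c$. Hence there are at least two factors. \qed

\subsection{Sub-Finsler metrics}

A sub-Finsler metric is a smooth field of Minkowski norms $\|\cdot\|$ on $D$. Its parametrized geodesics are the extremals of $\|\cdot\|^2$. Theorem \ref{thClass} gives the following extension of Szab\'o's theorem.

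\begin{cor}\label{corSz}
Let $(M,D,g)$ be complete and simply connected. The normal geodesics of $g$ are geodesics of a sub-Finsler metric on $D$ if and only if $M=M_0\times M_1\times\cdots\times M_r$, where $M_0$ is Riemannian or a point, and $\|u\|^2$ has the form \eqref{form}.
\end{cor}

Contact distributions, fat distributions, and non-integrable distributions of rank two are nowhere products. By Corollary \ref{corBS}, any sub-Riemannian metric on such a distribution is determined up to a constant factor by its parametrized geodesics, even among all sub-Finsler metrics.

For a quadratic Lagrangian, the second alternative of Corollary \ref{corBS} cannot occur. In this special case the corollary is the statement conjectured in \cite{JMZ} (see also \cite{LZ}): a metric that is not affinely rigid is locally a product.

\subsection{K-contact manifolds}

By Proposition \ref{propDec} and the proof of Theorem \ref{thClass}, a parallel Lagrangian on $D\setminus0$ is invariant under the horizontal holonomy group of a suitable rigging. The converse fails. The K-contact manifolds constructed in \cite{Gal} over products of K\"ahler manifolds have reducible horizontal holonomy, although they are nowhere products. By Theorem \ref{thTrans}, their canonical holonomy is locally transitive on a dense open set. So the failure of the de~Rham theorem for these spaces disappears when the Schouten connection is replaced by the canonical one.

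\subsection{Semisimple Lie groups}

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition of an irreducible symmetric space of rank at least two. The left-invariant structure with $D=\mathfrak p$ on the corresponding group is the natural candidate for a non-holonomic exception to the Berger--Simons theorem.

Indeed, every $\mathfrak k$-invariant Lagrangian on $\mathfrak p$ is a first integral of the geodesic flow. Here $\fj=\ad\mathfrak k|_{\mathfrak p}$, and the restricted root decomposition gives $\fj=\sum\fj_\nu$ at regular vectors $u$. Thus the conclusions of Lemma \ref{lemLevi} hold. However, $\mathfrak p$ is an irreducible $\fj$-module. By Proposition \ref{propRound}, the only parallel Lagrangians among these are the multiples of $|u|^2$.

\end{document}
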